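# Sampling and counting on linear hypergraphs up to the local lemma threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an exact sampler for proper $q$-colourings of $k$-uniform linear hypergraphs of maximum degree $\Delta\le q^{k-1}/(200k^2)$. Its expected running time is linear in the number of vertices and polynomial in $k,q,\Delta$. In particular, $q\ge 43\,\Delta^{1/(k-1)}$ colours suffice for every $k\ge3$. This proves a conjecture of Feng, Guo and Wang. Earlier algorithms needed either about $\Delta^{2/(k-1)}$ colours or $\Omega(\log n)$ colours. We also give randomised and deterministic approximate counting algorithms. The results follow from one criterion for general constraint satisfaction problems. It also covers $k$-CNF formulas in which two clauses share at most $b$ variables, up to degree $2^{k-b}/(100k^2)$.

## 1. Introduction

A hypergraph has *overlap $b$* if any two edges share at most $b$ vertices. It is *linear*, or *simple*, if $b=1$. A colouring is *proper* if no edge is monochromatic.

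By the Lovász local lemma [4], a $k$-uniform hypergraph of maximum degree $\Delta\le q^{k-1}/(ek)$ has a proper $q$-colouring. On general hypergraphs, approximate counting becomes hard much earlier, at degree about $q^{k/2}$ [8]. Three papers predict that this gap disappears when overlaps are small.

- Feng, Guo and Wang [5] conjectured that on linear hypergraphs the sampling threshold has the local lemma exponent, that is, $q\approx\Delta^{1/k}$.
- Galanis, Guo and Wang [8] conjectured that the counting threshold on linear hypergraphs is $\Delta\approx q^{k-1}$, up to logarithmic factors and factors polynomial in $k$.
- Qiu and Wang [17] suggested that general constraint systems of bounded overlap might be tractable when $pD\lesssim1$. Here $p$ bounds the violation probabilities and $D$ is the dependency degree.

### Previous results

For linear hypergraphs on $n$ vertices, Frieze and Anastos [7] gave a sampler for $q\ge\max\{C_k\log n,\ 500k^3\Delta^{1/(k-1)}\}$. For $q$ independent of $n$, Feng, Guo and Wang [5] needed $q\ge100\Delta^{(2+\delta)/(k-4/\delta-4)}$ and $k\ge20(1+\delta)/\delta$.

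The best previous bound for $q$ independent of $n$ is due to Liu, Wang, Yin, Zhang and Zhou [16]. They count and exactly sample arbitrary instances with $4ep(D+1)^2\le1$; see also Achlioptas [1] and Jain, Mizgerd and Pham [15]. This gives degree $\Delta\lesssim q^{(k-1)/2}/k$ for colourings and $\Delta\lesssim2^{k/2}/k$ for $k$-CNF formulas.

More is known in two special settings.

- For *monotone* linear formulas, Hermon, Sly and Zhang [14] reach degree $c2^k/k^2$. There is a perfect sampler in this range [18], and deterministic counting up to degree $2^{(1-o(1))k}$ [6].
- For *random* formulas, He, Wu and Yang [13] reached density about $2^{k/3}$. Chen, Lonkar, Wang, Yang and Yin [3] reached $2^k/\mathrm{poly}(k)$ and also treated random hypergraph colourings; see also [11].

### Results

Consider independent variables $X_v\sim\pi_v$ for $v\in\{0,\dots,n-1\}$. Each $\pi_v$ has full support on at most $q$ values, where $q\ge2$. There are $m$ constraints. A constraint $c$ has a scope $V(c)$ of between $1$ and $k$ variables, and is given by a nonempty list of at most $M$ forbidden assignments.

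Let $I_c$ indicate that $c$ is violated, and put $p_c=\mathbb E I_c$. Write $a\sim c$ if $a\ne c$ and their scopes meet. Let $D\ge1$ bound the number of neighbours of a constraint, and put $K=k+q+D+M$. Let $Z$ be the probability that all constraints hold.

For an assignment $h$ of $V(a)$, define
$$
\omega(c\mid a,h)=\mathbb E\Bigg[I_c(X)\prod_{\substack{u\in V(a)\cap V(c)\\ X_u=h_u}}\frac1{\pi_u(h_u)}\Bigg]\ \ge\ p_c .
$$
Our condition is that, for every constraint $a$ and every $h$,
$$
p_a+\sum_{c\sim a}\omega(c\mid a,h)\ \le\ \rho:=\frac1{100k}. \tag{$\star$}
$$

Arithmetic operations and biased coin flips have unit cost. Every $\mathrm{poly}(\cdot)$ below has degree bounded by an absolute constant.

**Theorem 1.** If $(\star)$ holds, then $Z>0$, and the following algorithms exist for $0<\varepsilon<1$.

- **(a)** An exact sampler for $X$ conditioned on all constraints, with expected time $(n+m)\,\mathrm{poly}(K)$.
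- **(b)** A randomised $(1\pm\varepsilon)$-approximation of $Z$, correct with probability at least $3/4$, with expected time $(n+m^2\varepsilon^{-2})\,\mathrm{poly}(K)$.
- **(c)** A deterministic $(1\pm\varepsilon)$-approximation of $Z$, with time $((n+m)/\varepsilon)^{O(kD\log q)}$.

**Corollary 2.** Let $b\ge1$. Theorem 1 applies to the following.

1. Proper $q$-colourings of $k$-uniform hypergraphs with overlap $b$ and $\Delta\le q^{k-b}/(200k^2)$.
2. CNF formulas with $k$ variables per clause, arbitrary signs, overlap $b$, and variable degree $\Delta\le2^{k-b}/(100k^2)$.
3. Any instance with uniform variables, overlap $b$, and $100kq^b\,p(D+1)\le1$, where $p=\max_c p_c$.
4. Any linear instance with $200k\,p_1(D+1)\le1$, where $p_1$ is the largest violation probability conditioned on the value of one variable.

*Proof.* The left side of $(\star)$ has at most $D+1$ terms, and at most $k\Delta$ terms in cases 1 and 2.

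In case 1, let $n_j$ count the shared vertices to which $h$ gives colour $j$. Since $\sum_jn_j\le b$,
$$
\omega=q^{-k}\sum_{j=1}^q q^{n_j}\le q^{-k}(q^b+q-1)\le2q^{b-k}.
$$
In cases 2, 3 and 4 we have $\omega\le2^{b-k}$, $\omega\le pq^b$ and $\omega\le p_c+p_1\le2p_1$, respectively. In each case $p_a$ obeys the same bound. ∎

For linear hypergraphs, the first condition reads $q\ge(200k^2\Delta)^{1/(k-1)}$. The constant $(200k^2)^{1/(k-1)}$ is below $43$ for $k\ge3$, and tends to $1$ as $k$ grows.

These bounds are close to known hardness results.

- On linear hypergraphs with $k\ge4$ and $\Delta\ge Ckq^{k-1}\ln q$, for an absolute constant $C$, there is no fully polynomial randomised approximation scheme for colourings unless $\mathrm{NP}=\mathrm{RP}$. Even finding a colouring is NP-hard when $\Delta\ge2kq^k\ln q+2q$ [8].
- For $1\le b\le k/2$ and $\Delta\ge5\cdot2^{k-b}+1$, approximate counting is NP-hard for monotone formulas of overlap $b$ [17].

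Corollary 2 therefore confirms all three predictions. It locates the counting threshold within a factor $O(k^3\log q)$ for linear colourings with $k\ge4$. For formulas, it does so within $O(k^2)$ at every overlap $b\le k/2$.

We do not close these remaining factors. For monotone linear formulas, our degree bound matches the order of [14] and does not improve it. For overlaps of $k/2$ or more, [16] is stronger.

### Method and credit

Our method has parallels with the approach of He, Wu and Yang [13]. Their sampler, which builds on [2, 12], treats a variable as a fresh coin and recurses only on a rare correction. They control the recursion by a witness made of nearly disjoint clauses. Each clause contributes almost all of its exposed variables to the probability bound, and costs only *one* factor of the degree.

We take from them the aim of using small overlaps to pay only one such factor. Our recursion is also on a rare correction, but a signed one. Their analysis needs every clause set up to linear size to be nearly disjoint. This fails in worst-case linear hypergraphs, which can contain dense designs. We use an encoding argument modelled on Razborov's proof [19] of Håstad's switching lemma [10].

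Each constraint of our witness is at distance two from an earlier one, which suggests $D^2$ choices. But the intermediate constraint need not be named, because it can be recovered as the first test that fails. This saves a factor of $D$.

As in [16], we insert constraints one at a time, expand into signed terms involving only sub-instances, and generate terms with their exact weights. Our sampler follows the resulting identities as a flow, in the spirit of the Garsia–Milne involution principle [9]. The proofs use no outside results.

## 2. Witnesses

Fix an order on the constraints. For a set $\mathcal B$ of constraints, write
$$
F_{\mathcal B}=\prod_{c\in\mathcal B}(1-I_c),\qquad Z(\mathcal B)=\mathbb E F_{\mathcal B}.
$$
Let $\Gamma(a)$ consist of $a$ and its neighbours. By $(\star)$,
$$
\sum_{c\in\Gamma(a)}p_c\le\rho. \tag{1}
$$
For any tuple of values of variables, $\pi(\cdot)$ is the product of their probabilities. Expectations of functions of such tuples are taken under this product measure.

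We need several independent copies of each variable. A *cell* is an integer $0\le\sigma<n^2+n$. It belongs to the variable $v(\sigma)=\sigma\bmod n$. A *table* $\xi$ assigns a value to every cell. The *window at $\tau$* is $[\tau,\tau+n)$, and it contains one cell of each variable.

Fix $\mathcal B$ and $c_0\notin\mathcal B$, and put $\tau_0=\min V(c_0)$. A *list* is a sequence
$$
\gamma=((c_0,\tau_0),\dots,(c_t,\tau_t))
$$
in which $\tau_0<\dots<\tau_t$, each $v(\tau_i)\in V(c_i)$, the scopes are pairwise disjoint, and $c_1,\dots,c_t\in\mathcal B$. A list determines the following objects.

- Put $\mathcal B_{-1}=\mathcal B$ and $\mathcal B_i=\mathcal B_{i-1}\setminus\Gamma(c_i)$. Write $\mathcal B_\gamma=\mathcal B_t$ and $U_\gamma=\bigcup_iV(c_i)$.
- $\mathcal T_i$ is the set of neighbours of $c_i$ in $\mathcal B_{i-1}$. For $i\ge1$ we omit those that contain $v(\tau_i)$ and come after $c_i$ in the constraint order.
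- The *block* $Q_i$ consists of the cells of $V(c_i)$ in the window at $\tau_i$. Its first cell $\tau_i$ is its *pivot*.
- A *test* is a pair $(i,a)$ with $a\in\mathcal T_i$. It *reads* the cells of $V(a)\setminus V(c_i)$ in the window at $\tau_i$. Tests are ordered lexicographically.
- $R_\gamma$ is the set of cells read by tests, excluding the non-pivot cells of blocks.

A list is a *witness* if $\tau_i\in R_{\gamma_{<i}}$ for every $i\ge1$, where $\gamma_{<i}$ is the prefix before entry $i$.

Let $x$ be an assignment of $U_\gamma$. The test $(i,a)$ *fails* on a table if the values it reads, together with $x|_{V(c_i)}$, violate $a$.

For $s\in\{0,1\}^t$, form $\xi^s$ by writing $x$ into the blocks $Q_1,\dots,Q_t$, except that the pivot $\tau_j$ keeps its old value when $s_j=1$. Let $g(s)=1$ if no test fails on $\xi^s$, and $g(s)=0$ otherwise. Define
$$
W_\gamma(x,\xi)=\prod_{i=0}^tI_{c_i}(x)\sum_{s\in\{0,1\}^t}(-1)^{t-|s|}g(s).
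$$
This depends on $\xi$ only through $R_\gamma$. Also $|W_\gamma|\le2^t$ and $|R_\gamma|\le kD(t+1)$. We use two further facts.

**(P1)** *If the test $(i,a)$ reads a cell of a variable in $V(c_j)$, then $j>i$.*

Indeed, $a\in\mathcal B_{i-1}$ is disjoint from $c_0,\dots,c_{i-1}$, and the test reads no variable of $c_i$.

**(P2)** *Every $\sigma\in R_\gamma$ with $\sigma>\tau_t$ lies in the window at $\tau_t$, and $v(\sigma)\notin U_\gamma$.*

If $(i,a)$ reads $\sigma$, then $\sigma<\tau_i+n\le\tau_t+n$. If also $v(\sigma)\in V(c_j)$, then (P1) gives $\tau_j<\sigma<\tau_j+n$. So $\sigma$ is a non-pivot cell of $Q_j$, contrary to $\sigma\in R_\gamma$.

## 3. The recursion

Let $\mathcal A$ be an initial segment of the constraints, with last element $c^*$. We build a tree that expresses $Z(\mathcal A\setminus\{c^*\})$ as a multiple of $Z(\mathcal A)$.

Each node $N$ carries an integer-valued function $f_N(\eta,X)$. Here $X$ is an assignment of all variables, and $\eta$ is a tuple of auxiliary values. There are two kinds of node.

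A **rest node** has a set $\mathcal B\subseteq\mathcal A$ and a function
$$
f_N=w_N(\eta)F_{\mathcal B}(X).
$$
The *missing* constraints $\mathcal A\setminus\mathcal B$ are kept on a stack. The root has $\mathcal B=\mathcal A\setminus\{c^*\}$ and $w=1$. The leaves are the rest nodes with $\mathcal B=\mathcal A$.

A **scan node** inherits $\mathcal B$ and $w$ from its nearest rest ancestor, whose top missing constraint is $c_0$. It has a witness $\gamma$ and a time $\tau\ge\tau_t$. Its additional auxiliary values are the $\xi_\sigma$ with $\sigma\in R_\gamma$ and $\sigma\le\tau$. Let $\xi[\tau,X]$ be the table that agrees with $\xi$ up to $\tau$ and holds $X_{v(\sigma)}$ in each cell $\sigma>\tau$. Then
$$
f_N=w\cdot W_\gamma\big(X|_{U_\gamma},\,\xi[\tau,X]\big)\,F_{\mathcal B_\gamma}(X).
$$

Children are created by three rules.

- **Split.** A non-leaf rest node has two children. The first is the rest node with $\mathcal B\cup\{c_0\}$ and the same $w$. The second is the scan node with $\gamma=((c_0,\tau_0))$ and $\tau=\tau_0$.
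- **Swap.** At a scan node, suppose $R_\gamma$ has a cell after $\tau$, and let $\sigma$ be the least one. The first child is $(\gamma,\sigma)$. For each $c\in\mathcal B_\gamma$ containing $v(\sigma)$, there is also a child with time $\sigma$ and with $(c,\sigma)$ appended to $\gamma$.
- **Refresh.** If $R_\gamma$ has no cell after $\tau$, the only child is the rest node with set $\mathcal B_\gamma$ and coefficient $w\cdot W_\gamma(x,\xi)$. Here $x$ is a new auxiliary assignment of $U_\gamma$.

Appending $(c,\sigma)$ does not change $R_\gamma\cap[0,\sigma]$. So all children of a Swap have the same single new auxiliary value $\xi_\sigma$.

The *size* $|N|$ is the total number of entries in the completed witnesses above $N$ and in its current witness, if it has one. A Split or Swap increases the size by one unless we take the first child. There is one leaf of size zero, which we call $L_0$.

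Each entry removes at most $D+1$ constraints and creates at most $D$ tests. Hence the depth of $N$ and the length of $\eta$ are both $O(kD(|N|+1))$.

**Lemma 3.** Let $N$ be a non-leaf node with children $N'$. There is a $\pi$-preserving involution $\iota$ on the children's arguments under which $f_N-\sum_{N'}f_{N'}$ changes sign. In particular $\mathbb Ef_N=\sum_{N'}\mathbb Ef_{N'}$. Moreover,
$$
\mathbb E|f_N|\le\sum_{N'}\mathbb E|f_{N'}|.
$$

*Proof.* For a Split, the children's functions are $w(1-I_{c_0})F_{\mathcal B}$ and $wI_{c_0}F_{\mathcal B}$. Take $\iota$ to be the identity.

For a Refresh, let $\iota$ exchange $x$ and $X|_{U_\gamma}$. Since $F_{\mathcal B_\gamma}$ does not depend on $X|_{U_\gamma}$, this exchanges $f_N$ and $f_{N'}$.

For a Swap, put $v=v(\sigma)$ and let $\iota$ exchange $X_v$ and $\xi_\sigma$. Let $X'$ be $X$ with $X_v$ replaced by $\xi_\sigma$. Abbreviate
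$$
W(X)=W_\gamma(X|_{U_\gamma},\xi[\tau,X]),\qquad F=F_{\mathcal B_\gamma}.
$$
Then $f_N=wW(X)F(X)$. By (P2), the first child has function $wW(X')F(X)$.

Consider the child for $c$. The non-pivot cells of its new block already hold the values of $X$. The pivot holds $\xi_\sigma$ if the new bit is $1$, and $X_v$ if it is $0$. By (P1), the new tests read no block, so they are evaluated on $X$. The child's function is therefore
$$
w\,\big(W(X')-W(X)\big)\,H_c(X),\qquad H_c=I_c\,F_{\mathcal T_{t+1}}F_{\mathcal B_\gamma\setminus\Gamma(c)} .
$$

Let $F_0$ indicate that all constraints of $\mathcal B_\gamma$ not containing $v$ hold. By the definition of $\mathcal T_{t+1}$, we have $H_c=1$ exactly when $F_0=1$ and $c$ is the first violated constraint of $\mathcal B_\gamma$ containing $v$. Thus $F+\sum_cH_c=F_0$, and
$$
f_N-\sum_{N'}f_{N'}=w\,\big(W(X)-W(X')\big)F_0(X).
$$
This changes sign under $\iota$, because $F_0$ does not depend on $X_v$.

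The same calculation with $|w|$ and $|W|$ in place of $w$ and $W$ gives
$$
\mathbb E|f_N|=\mathbb E\big[|wW(X')|F(X)\big]+\sum_c\mathbb E\big[|w|\,(|W(X')|-|W(X)|)\,H_c(X)\big].
$$
The triangle inequality finishes the proof. ∎

## 4. A switching lemma for witnesses

The next lemma is the main step. Since probabilities sum to at most one, it implies
$$
\sum_\gamma4^t\,\mathbb E|W_\gamma|\le\tfrac32p_{c_0}.
$$

**Lemma 4.** There is a randomised procedure $\mathsf{Search}(\mathcal B,c_0)$ that either aborts or outputs a triple $(\gamma,x,\xi|_{R_\gamma})$, where $\gamma$ is a witness. A triple whose witness has $t+1$ entries is output with probability exactly
$$
\frac{2\cdot4^t}{3p_{c_0}}\;\pi(x)\,\pi(\xi|_{R_\gamma})\,|W_\gamma(x,\xi)|. \tag{2}
$$
The expected time is $\mathrm{poly}(K)$, and the expected number of entries output is at most $3/2$.

*Proof.* We describe a random search, show that it reaches every nonzero term with sufficient probability, and then correct the probabilities by rejection.

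**Step 1: the search.** We maintain a list, an assignment $x$ of its scopes, a bit for each entry after the first, and a table $\xi$.

Initially the list is $((c_0,\tau_0))$. The assignment $x$ is drawn from $\pi$ conditioned on violating $c_0$, and the table is drawn independently from $\pi$. Cells are generated only when inspected. Then we repeatedly do one of the following.

- With probability $2/3$, stop.
- With probability $1/6$, let $T$ be the first test of the current list that fails on the current $\xi^s$, and make a guess at $T$.
- With probability $1/6$, make another guess at the previous $T$.

A *guess* at $T=(i,a)$ consists of:

- a constraint $c\sim a$, and a cell $\tau$ of one of its variables in the window of $T$;
- a bit, and an assignment $y$ that violates $c$;
- an assignment $z$ to the set $O$ of cells that $T$ reads in the block of $(c,\tau)$.

We require $\xi_\sigma\in\{y_{v(\sigma)},z_\sigma\}$ for every $\sigma\in O$. Each such guess is chosen with probability
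$$
50\,\frac{\pi(y)\pi(z)}{\pi(\xi|_O)}. \tag{3}
$$
We then insert $(c,\tau)$ and its bit into the list in time order, extend $x$ by $y$, and write $z$ into the cells $O$.

We check that (3) sums to at most one. Fix $c$, $\tau$ and the bit. The sum of $\pi(z)/\pi(\xi|_O)$ over permitted $z$ factors over cells. A cell contributes $1/\pi(\xi_\sigma)$ if $y_{v(\sigma)}=\xi_\sigma$, and $1$ otherwise. Summing over $y$ with weights $\pi(y)$ gives at most $\omega(c\mid a,h)$, where $h$ is any fixed assignment extending the values of $\xi$ in the cells read by $T$. There are two bits and at most $k$ choices of $\tau$. By $(\star)$, the total is at most $50\cdot2k\cdot\rho=1$.

The factorisation also lets us draw a guess in time $\mathrm{poly}(K)$. We abort with the leftover probability. We also abort if the required test does not exist, or if the insertion does not give a list.

**Step 2: a canonical run for each term.** Fix a witness $\gamma$, an assignment $x$ and a full table $\xi$ with $W_\gamma(x,\xi)\ne0$. We construct an initial table $\zeta$, and a run from it that stops at $(\gamma,x,\xi)$. All free choices below are made lexicographically.

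Initially the blocks $1,\dots,t$ are *unknown*. When a block becomes known, we fix its bit. We maintain the invariant
$$
\sum_{\text{unknown bits}}(-1)^{|s|}g(s)\ne0, \tag{4}
$$
which holds initially because $W_\gamma\neq0$.

At any stage, call a table a *candidate* if it satisfies two conditions:

- It agrees with $\xi^s$ outside the unknown blocks. This depends only on the fixed bits.
- Each cell $\sigma$ of an unknown block holds $\xi_\sigma$ or $x_{v(\sigma)}$.

Every completion $s$ of the fixed bits gives a candidate $\xi^s$.

Suppose some block is unknown, and let $j^*$ be the least unknown index. By (4), the restriction of $g$ to completions depends on $s_{j^*}$. So some test that reads the pivot $\tau_{j^*}$ fails on a candidate. By (P1), the first coordinate of that test is less than $j^*$.

Let $T=(i,a)$ be the first test of $\gamma$ that fails on some candidate. We have just shown that it exists and that
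$$
i<j^*. \tag{5}
$$
By (4), some completion has $g(s)=1$, so $T$ also passes on some candidate. Hence $T$ reads at least one unknown block.

Let $J$ be the set of indices of the unknown blocks that $T$ reads. For $j\in J$, let $O_j$ be the cells of $Q_j$ read by $T$. Choose a candidate on which $T$ fails, and copy its values on these sets $O_j$ into $\zeta$.

The sum (4) is the sum of its restrictions over the settings of the bits in $J$. Choose a setting whose restricted sum is nonzero, and declare the blocks in $J$ known. Repeat until all blocks are known. Finally, put $\zeta=\xi$ outside $O_1\cup\dots\cup O_t$.

The *canonical run* starts with $x|_{V(c_0)}$ and $\zeta$. For each stage above, it selects a new test and makes one guess at it for each $j\in J$. That guess consists of $c_j$, $\tau_j$, $s_j$, $y=x|_{V(c_j)}$ and $z=\xi|_{O_j}$. After the last stage it stops.

We verify by induction that this run is possible. At the start of a stage, its list consists of entry $0$ and the known entries. Its table equals $\zeta$ on the unknown blocks and $\xi$ elsewhere. The overwritten table on which it evaluates tests is therefore a candidate. On the cells read by $T$, this candidate agrees with the chosen failing one. So $T$ fails, and every earlier test of $\gamma$ passes.

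The current list begins with entries $0,\dots,j^*-1$ of $\gamma$, and each $\mathcal T_{i'}$ depends only on entries up to $i'$. By (5), the current list and $\gamma$ have the same tests up to and including $T$. The search therefore selects exactly $T$.

The guesses are also permitted. Suppose $T$ reads $\sigma\in Q_j$. Then $a$ meets $c_j$, and $a\ne c_j$ because $a$ also meets $c_i$. By (P1),
$$
\tau_i<\tau_j\le\sigma<\tau_i+n,
$$
so $\tau_j$ lies in the window of $T$. Also $x$ violates $c_j$, and $\zeta_\sigma\in\{x_{v(\sigma)},\xi_\sigma\}$ on $O_j$. The guess restores $\xi$ on $O_j$, which completes the induction.

The sets $O_j$ are disjoint, and $\zeta=\xi$ elsewhere. So the canonical run has probability
$$
\frac{\pi(x|_{V(c_0)})}{p_{c_0}}\,\pi(\zeta)\cdot\frac23\prod_{j=1}^t\frac{50}{6}\,\frac{\pi(x|_{V(c_j)})\,\pi(\xi|_{O_j})}{\pi(\zeta|_{O_j})}
=\frac{2}{3p_{c_0}}\Big(\frac{25}3\Big)^t\pi(x)\pi(\xi).
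$$

**Step 3: rejection.** When the search stops, check that its list is a witness, that $W_\gamma\neq0$, and that the run was the canonical one for its result. If so, accept with probability $(12/25)^t|W_\gamma|$, which is at most $1$. Otherwise abort. Summing over the cells outside $R_\gamma$ gives (2).

The check takes time $2^t\,\mathrm{poly}(t,K)$. Indeed, the sums (4) have at most $2^t$ terms, and we decide whether a test fails on some candidate by going through its forbidden assignments. The search makes at least $t$ guesses with probability at most $3^{-t}$. Both expectation bounds follow. ∎

## 5. Convergence and counting

Call a leaf other than $L_0$ *nontrivial*.

**Lemma 5.**

1. Let $\mathcal N$ be a set of rest nodes of positive size, none an ancestor of another. Then
$$
\sum_{N\in\mathcal N}3^{|N|}\,\mathbb E|w_N|\le1. \tag{6}
$$
2. There is a procedure $\mathsf{Draw}$, with expected time $\mathrm{poly}(K)$, that outputs each pair $(L,\eta)$, for $L$ a nontrivial leaf, with probability exactly $\pi(\eta)|w_L(\eta)|$. Otherwise it aborts.

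*Proof.* Descend randomly from the root. Consider a rest node whose top missing constraint is $c_0$. With probability $1-6p_{c_0}$, add $c_0$ to $\mathcal B$. Otherwise call $\mathsf{Search}(\mathcal B,c_0)$, and abort if it aborts. Each witness corresponds to exactly one completed scan, so an output determines the next rest node and its new auxiliary values.

By (2), the descent reaches $(N,\eta)$ with probability
$$
\beta_N\,4^{|N|}\,\pi(\eta)|w_N(\eta)|,
$$
where $\beta_N$ is the product of the factors $1-6p_c$ over all additions made on the way.

Suppose $|N|\ge1$. Charge each addition to the witness entry that removed that constraint. Charge the initially missing $c^*$ to the first entry of the first witness, whose constraint is $c^*$ itself. An entry $c_i$ is charged at most once for each member of $\Gamma(c_i)$. By (1),
$$
\beta_N\ge(1-6\rho)^{|N|}\ge(3/4)^{|N|}.
$$
The descent reaches at most one node of $\mathcal N$, which proves (6).

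For $\mathsf{Draw}$, run the descent. At a nontrivial leaf $L$, accept with probability $1/(\beta_L4^{|L|})$. In all other cases abort.

To bound the time, let $\phi$ be the sum of $p_c$ over missing constraints, with $\phi=0$ after an abort. By (1) and Lemma 4, a step at $c_0$ changes $\phi$ in expectation by at most
$$
-p_{c_0}(1-6p_{c_0})+6p_{c_0}\cdot\tfrac32\rho\le-\tfrac12p_{c_0}.
$$
Initially $\phi\le\rho$, so the expected sum of $p_{c_0}$ over all steps is at most $2\rho$. The expected number of calls to $\mathsf{Search}$ is thus at most $12\rho$. Each entry output causes at most $D+1$ further additions. The time bound follows. ∎

Cut the tree immediately after the $r$-th Refresh on every branch. The remaining tree is finite. By (6), the sum of $\mathbb E|f_N|$ over the cut nodes is at most $3^{-r}$. Apply Lemma 3 repeatedly and let $r\to\infty$. We obtain
$$
Z(\mathcal A\setminus\{c^*\})=Z(\mathcal A)\Big(1+\sum_{L\ne L_0}\mathbb Ew_L\Big), \tag{7}
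$$
and, for every node $N$,
$$
\mathbb E|f_N|\le Z(\mathcal A)\sum_{\text{leaves }L\text{ at or below }N}\mathbb E|w_L|. \tag{8}
$$
Since $Z(\varnothing)=1$, equation (7) shows inductively that $Z(\mathcal A)>0$ for every initial segment. In particular $Z>0$.

Let $\mathcal A_j$ consist of the first $j$ constraints, and put $r_j=Z(\mathcal A_{j-1})/Z(\mathcal A_j)\ge1$. Then $1/Z=\prod_jr_j$.

**Proof of Theorem 1(b).** Run $\mathsf{Draw}$ for $\mathcal A_j$. Return $1+\operatorname{sign}w_L(\eta)$ if it outputs $(L,\eta)$, and $1$ if it aborts. By (7), this has mean $r_j$. Its variance is at most $1$.

Average $S=\lceil100m/\varepsilon^2\rceil$ independent copies for each $j$, and multiply the averages. The product has mean $1/Z$ and relative variance at most $(1+1/S)^m-1\le\varepsilon^2/50$. By Chebyshev's inequality, its relative error is at most $\varepsilon/2$ with probability at least $3/4$. Output its reciprocal, or $0$ if it vanishes. ∎

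**Proof of Theorem 1(c).** Truncate the series (7) at size $\ell=\lceil\log_3(4m/\varepsilon)\rceil$. By (6), the error in each $r_j$ is at most $\varepsilon/(4m)$, which suffices.

A leaf of size at most $\ell$ has depth $O(kD\ell)$. The route to it takes the first child at all but at most $\ell$ nodes, and each node has at most $D+2$ children. So there are $2^{O(kD\ell)}$ such leaves, and we can enumerate them within the same bound. Each $\mathbb Ew_L$ is computed by summing over $q^{O(kD\ell)}$ values of $\eta$. ∎

## 6. Exact sampling

Let $\mu_{\mathcal B}$ denote $\pi$ conditioned on the constraints of $\mathcal B$. We turn a sample from $\mu_{\mathcal A\setminus\{c^*\}}$ into a sample from $\mu_{\mathcal A}$ in expected time $\mathrm{poly}(K)$. Starting from $\pi$ and doing this $m$ times proves Theorem 1(a).

### The network

There are two kinds of vertex. A *state* is a pair $(N,\alpha)$, where $\alpha=(\eta,X)$ is an argument of $f_N$. A *junction* is a non-leaf node $N$ together with an orbit of its involution $\iota$ from Lemma 3.

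For each $\alpha$ in that orbit, let $\alpha^-$ be $\alpha$ without the children's new auxiliary values. Add these edges:

- from $(N,\alpha^-)$ to the junction, with flow $\pi(\alpha)f_N(\alpha^-)$;
- from the junction to $(N',\alpha)$, with flow $\pi(\alpha)f_{N'}(\alpha)$, for every child $N'$.

A negative flow means a positive flow in the opposite direction.

By Lemma 3, flow is conserved at each junction. Summing over the new auxiliary values shows that it is conserved at every state other than those of the root and the leaves. The root state $X$ supplies $\pi(X)F_{\mathcal A\setminus\{c^*\}}(X)$. The leaf state $(L,\eta,X)$ has net inflow
$$
\pi(\eta)w_L(\eta)\cdot\pi(X)F_{\mathcal A}(X).
$$

Some of these inflows are negative. Whenever $w_L(\eta)<0$, add an edge from $(L_0,X)$ to $(L,\eta,X)$ with flow $\pi(\eta)|w_L(\eta)|\,\pi(X)F_{\mathcal A}(X)$. This restores conservation at the negative leaf states. By (6), the new edges use at most a third of the flow entering $(L_0,X)$.

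Now the root states are the only sources, and the positive leaf states are the only sinks. The total absorbed at states with assignment $X$ is
$$
\Big(1+\sum_{L\neq L_0}\mathbb Ew_L\Big)\pi(X)F_{\mathcal A}(X).
$$
Divide all flows by $Z(\mathcal A\setminus\{c^*\})$. The supply becomes $\mu_{\mathcal A\setminus\{c^*\}}$. By (7), the absorption has total mass one, and its $X$-marginal is $\mu_{\mathcal A}$.

### The walk

Start at the root state given by the input sample. At each vertex, follow an outgoing edge or stop, with probabilities proportional to the outgoing flows and the absorption. Explicitly:

1. At a non-leaf state with $f_N>0$, draw the new auxiliary values from $\pi$ and move to the junction below.
2. At a state with $f_N<0$, move to the junction above.
3. At a junction, choose among the edges to child states with $f>0$ and to parent states with $f<0$, in proportion to $|f|$.
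4. At a nontrivial leaf with $f_L>0$, stop and output $X$.
5. At $(L_0,X)$, run $\mathsf{Draw}$. If it outputs $(L,\eta)$ with $w_L(\eta)<0$, move to $(L,\eta,X)$. Otherwise stop and output $X$.

Step 5 has the required probabilities by Lemma 5.

### Correctness

Let $\lambda$ be the supply vector and $P$ the substochastic transition matrix. Let $\theta(u)$ be the total flow through the vertex $u$, including any supply. Conservation says that $\theta=\lambda+\theta P$. By induction, $\sum_{j\le r}\lambda P^j\le\theta$ for every $r$. So the expected number of visits to $u$ is at most $\theta(u)$.

For a state,
$$
\theta(N,\alpha)=\frac{\pi(\alpha)|f_N(\alpha)|}{Z(\mathcal A\setminus\{c^*\})}.
$$
By (8), the expected number of visits to states of $N$ is at most
$$
\sum_{\text{leaves }L\text{ at or below }N}\mathbb E|w_L|. \tag{9}
$$
A leaf $L$ has $O(kD(|L|+1))$ ancestors. By (6), the sum of (9) over all $N$ is therefore finite, and the walk stops almost surely.

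The probability of stopping at any vertex is at most the absorption there. Both quantities sum to one over all vertices, so they are equal. Hence the output has law exactly $\mu_{\mathcal A}$.

### Running time

We update $X$ in place and store the route from the root to the current node.

The choice at a junction is local. All its flows share a factor, which is $wF_{\mathcal B}$ for a Split, $wF_0$ for a Swap, and $wF_{\mathcal B_\gamma}$ for a Refresh. This factor is nonzero, because the walk arrived along an edge with nonzero flow. Its indicator part therefore equals $1$ and need not be evaluated. We only evaluate witness functions, and either $c_0$ or the constraints at one variable.

Moving from a state of $N$ to the next state thus costs $2^{|N|}\,\mathrm{poly}(|N|,K)$, apart from calls to $\mathsf{Draw}$. By (9), the expected number of those calls is at most one. Sizes do not decrease down the tree. By (9) and the depth bound, the total expected time is at most
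$$
\mathrm{poly}(K)+\sum_{L\ne L_0}2^{|L|}\,\mathrm{poly}(|L|,K)\,\mathbb E|w_L|.
$$
By (6), this is $\mathrm{poly}(K)$. This completes the proof of Theorem 1. ∎
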